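\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\ah}{a_{\mathrm{hom}}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\expec}[1]{\left\langle #1 \right\rangle}
\newcommand{\step}[2]{\medskip\noindent\textit{Step} #1. #2\par\nopagebreak\smallskip\noindent\ignorespaces}

\title[Critical exponents of the homogenized coefficient]
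{Critical exponents of the homogenized coefficient of discrete elliptic equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the discrete elliptic operator on $\Z^d$ with independent conductances, equal to $1$ with probability $p$ and to $\lambda\in[0,1]$ otherwise. For $d\ge 11$ we prove that its homogenized coefficient is comparable to
$$(p-p_c)_+^3+\lambda\ln\frac{3}{|p-p_c|+\lambda^{1/3}},$$
uniformly in $p$ and $\lambda$, where $p_c$ is the percolation threshold. In particular the conductivity exponent of percolation exists and equals $3$, as predicted by de Gennes in 1976. The main step is a sharp lower bound on the number of disjoint crossings of a cube in slightly supercritical percolation. It also identifies the flow exponent $5/2$ and the order of the shift of the threshold in a slab.
\end{abstract}

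\maketitle

\section{Introduction}

\noindent We determine the order of magnitude of the homogenized coefficient of a random two-phase network in high dimensions, uniformly in the contrast and in the proportion of the phases. We first recall what is known at fixed contrast. Let $\ba$ be a field of independent and identically distributed diagonal matrices with entries in $[\lambda,1]$, and let $u_h$ solve $\nabla_h^*\ba(\frac\cdot h)\nabla_hu_h=f$ on the unit torus discretized with mesh size $h$. For $d>2$, Gloria, Neukamm and Otto \cite{GNO} proved the optimal two-scale expansion
\begin{equation}\label{eq:GNO}
\Big\langle\big\|u_h-u_{0,h}-h\sum_{j=1}^d\phi_j(\tfrac\cdot h)\nabla_{h,j}u_{0,h}\big\|_{H^1}^2\Big\rangle^{1/2}\le C(d,\lambda)\,h\,\|f\|_{L^2}.
\end{equation}
Here the $\phi_j$ are the correctors, and $u_{0,h}$ solves the equation with the constant homogenized coefficient. The quantitative theory has since been extended to continuum equations, see \cite{AKM}, and to supercritical percolation clusters \cite{AD}. More recently the dependence on $\lambda$ has become the central question. Following \cite{AK}, Armstrong, Kuusi and Loher \cite{AKL} showed that homogenization sets in at a scale which is at most polynomial in the contrast.

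These results compare the random equation with the homogenized one. They do not locate the homogenized coefficient itself between the harmonic and the arithmetic mean of $\ba$, which may differ by a factor of order $1/\lambda$. The basic example is the network whose conductances equal $1$ with probability $p$ and $\lambda$ otherwise. Its homogenized coefficient $\ah(p,\lambda)$ passes from order $\lambda$ to order $1$ as $p$ crosses the threshold $p_c$ of bond percolation. Since the 1970s this transition has been expected to obey power laws,
\begin{equation}\label{eq:exponents}
\ah(p,0)\approx(p-p_c)^{\mathsf t}\ \text{ as }p\downarrow p_c,\qquad
\lim_{\lambda\downarrow0}\frac{\ah(p,\lambda)}\lambda\approx(p_c-p)^{-\mathsf s}\ \text{ as }p\uparrow p_c,
\end{equation}
with $\mathsf t=3$ and $\mathsf s=0$ above six dimensions. We refer to de Gennes \cite{dG}, Straley \cite{Str} and Stephen \cite{Ste}, and to Skal and Shklovskii \cite{SS} for the underlying geometric picture.

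The rigorous theory goes back to Grimmett and Kesten \cite{GK} and to Chayes and Chayes \cite{CC}. Together with the theorem of Grimmett and Marstrand \cite{GM} it shows that $\ah(p,0)>0$ for all $p>p_c$. The work \cite{CC} is the closest to ours. It relates $\mathsf t$ to other exponents of supercritical percolation by inequalities, one of which is saturated by the mean-field values. In high dimensions the critical and subcritical phases are now well understood \cite{HS,BA,FH,KN,CHS,HMS}, and so is the resistance of critical clusters \cite{KNAO}. Much less is known just above $p_c$. Bounding the conductivity by the density of the backbone gives $\ah(p,0)\lesssim(p-p_c)^2$. In the other direction, the quantitative version \cite{DKT} of \cite{GM} controls the correlation length only by $\exp(C(p-p_c)^{-2})$. We are not aware of an earlier lower bound on $\ah(p,0)$ by a power of $p-p_c$ in any dimension $d\ge3$.

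\medskip

\noindent Our setting is the following.
\begin{enumerate}[(a)]
\item The operator is the \textbf{finite-difference operator} $\nabla^*\ba\nabla$ on $\Z^d$. Here $\nabla_iu(x)=u(x+\ee_i)-u(x)$, the matrix $\ba(x)$ is diagonal, and $\ba^{ii}(x)$ is the conductance of the edge $\{x,x+\ee_i\}$.
\item The conductances are \textbf{independent with two values}. An edge is open, with conductance $1$, with probability $p\in[0,1]$. Otherwise it has conductance $\lambda\in[0,1]$. By symmetry the homogenized matrix is a multiple of the identity, with factor
\begin{equation}\label{eq:ahom}
\ah(p,\lambda)=\inf_\phi\En_{p,\lambda}(\phi),\qquad
\En_{p,\lambda}(\phi):=\expec{(\ee_1+\nabla\phi)\cdot\ba(\ee_1+\nabla\phi)}.
\end{equation}
The infimum runs over stationary random fields $\phi$ with finite second moment.
\item The \textbf{dimension is high}, $d\ge11$; see however Remark~\ref{rem:dim}.
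\end{enumerate}
Our main result gives matching upper and lower bounds in the whole range of parameters.

\begin{theo}\label{th:main}
Let $d\ge11$. For all $p,\lambda\in[0,1]$,
\begin{equation}\label{eq:main}
\ah(p,\lambda)\ \sim\ (p-p_c)_+^3+\lambda\ln\frac{3}{|p-p_c|+\lambda^{1/3}},
\end{equation}
where the last term is $0$ if $\lambda=0$. The multiplicative constants depend only on $d$.
\end{theo}

\noindent In particular the predictions \eqref{eq:exponents} hold, and $\mathsf s=0$ stands for a logarithmic divergence.

\begin{coro}\label{cor:1}
Let $d\ge11$. Then
\begin{align}
\ah(p,0)&\sim(p-p_c)^3&&\text{for }p>p_c,\label{eq:t}\\
\lim_{\lambda\downarrow0}\lambda^{-1}\ah(p,\lambda)&\sim\ln\tfrac1{p_c-p}&&\text{for }p<p_c,\label{eq:s}\\
\ah(p_c,\lambda)&\sim\lambda\ln\tfrac1\lambda&&\text{for }0<\lambda\le\tfrac12.\label{eq:u}
\end{align}
In the last case the corrector satisfies $\expec{|\ee_1+\nabla\phi_1|^2}\sim\ln\frac1\lambda$.
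\end{coro}

\noindent The difficult part of Theorem~\ref{th:main} is the lower bound in \eqref{eq:t}. It comes from the following result on percolation. Let $\Phi_R$ be the maximal number of edge-disjoint open paths in the cube $\{0,\dots,R\}^d$ that join the faces $\{x_1=0\}$ and $\{x_1=R\}$.

\begin{theo}\label{th:flow}
Let $d\ge11$. There are constants $c,C>0$ depending only on $d$ such that for all $p=p_c+\e\in(p_c,1]$ and all $R\ge C\e^{-1/2}$,
\begin{equation}\label{eq:flow}
\Prob\big[\Phi_R\le c\,\e^{5/2}R^{d-1}\big]\le\exp\big(-c\,\e^{5/2}R^{d-1}\big).
\end{equation}
The exponent $5/2$ is optimal:
\begin{equation}\label{eq:flow-upper}
\limsup_{R\uparrow\infty}R^{1-d}\expec{\Phi_R}\le C\e^{5/2}.
\end{equation}
\end{theo}

\noindent The construction behind \eqref{eq:flow} also gives the sharp rate in the theorem of Grimmett and Marstrand.

\begin{coro}\label{cor:slab}
Let $d\ge11$. For all integers $W\ge1$, the percolation threshold of the slab $\mathbb S_W=\Z^2\times\{0,\dots,W\}^{d-2}$ satisfies $p_c(\mathbb S_W)-p_c\sim W^{-2}$.
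\end{coro}

\noindent The exponents can be read as follows. At $p=p_c+\e$ the natural length is $L=\e^{-1/2}$. A cube of side $L$ is crossed by about $L^{d-6}$ critical clusters \cite{Aiz}, and each behaves like a wire of resistance $L^2$. Theorem~\ref{th:flow} says that the additional open edges splice a fixed proportion of these wires into disjoint wires of arbitrary length. The conductivity is then of order $L^{2-d}L^{d-6}L^{-2}=\e^3$. The logarithm in \eqref{eq:main} has another origin. Finite clusters are polarized by the field in the weak phase, and each dyadic range of cluster sizes contributes an amount of order $\lambda$.

\begin{rem}[Dimension]\label{rem:dim}
We use $d\ge11$ only to quote Lemmas~\ref{L:two} and~\ref{L:arm} below. Our arguments are valid in every dimension $d>6$ in which these two lemmas hold. We prove nothing for $d\le6$, where a different behavior is expected.
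\end{rem}

\begin{rem}[Random walk]
The random walk on the infinite cluster that jumps across each open edge at rate one has diffusivity $\ah(p,0)/\theta(p)$, where $\theta(p)$ is the density of that cluster \cite{DFGW}. Since $\theta(p)\sim p-p_c$ by \cite{BA,FH}, it follows from \eqref{eq:t} that this diffusivity is of order $(p-p_c)^2$.
\end{rem}

\subsection*{Notation}
\begin{itemize}
\item $\Prob$ and $\expec{\cdot}$ denote probability and expectation, and $\#A$ is the cardinality of $A$.
\item For $x\in\Z^d$, $|x|$ is the maximum norm, and $B_t=\{x\in\Z^d:|x|\le t\}$. Gradients are measured in the Euclidean norm.
\item $\lesssim$ and $\gtrsim$ are inequalities up to a factor depending only on $d$, and $\sim$ means that both hold.
\item $g_\alpha(x)=(1+|x|)^{\alpha-d}$. For fixed $\alpha,\beta\in(0,d)$ we shall often use the elementary bounds
\begin{equation}\label{eq:conv}
g_\alpha*g_\beta\lesssim g_{\alpha+\beta}\ \text{ if }\alpha+\beta<d,\qquad\quad
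\sup_x\sum_{z\in A}g_\alpha(x-z)\lesssim(\#A)^{\alpha/d}.
\end{equation}
\end{itemize}

\section{The ensemble near the threshold and the homogenized coefficient}

\noindent This section collects the results on percolation that we quote, two simple tools for changing the parameter $p$, and the properties of \eqref{eq:ahom} that we need.

\subsection{Critical and subcritical estimates}
We attach independent labels, uniform on $[0,1]$, to the edges, and call an edge $p$-open if its label is at most $p$. Recall that $0<p_c<\frac12$. Let $\tau_p(x)$ be the probability that $0$ and $x$ are joined by a $p$-open path, and set $\tau=\tau_{p_c}$. Let $\pi_p(t)$ be the probability that $0$ is joined to some $x$ with $|x|\ge t$, so that $\pi_p(t)=1$ for $t\le0$.

\begin{lemma}[Hara \cite{Ha}, Fitzner \& van der Hofstad \cite{FH}]\label{L:two}
For $d\ge11$ we have $\tau\sim g_2$.
\end{lemma}

\begin{lemma}[Kozma \& Nachmias \cite{KN}; Chatterjee, Hanson \& Sosoe \cite{CHS}; Hutchcroft, Michta \& Slade \cite{HMS}]\label{L:arm}
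For $d\ge11$ there is $c_0>0$ such that for all $q\le p_c$ and $t>0$,
$$\pi_q(t)\lesssim t^{-2}\exp\big(-c_0\sqrt{p_c-q}\;t\big).$$
\end{lemma}

\noindent The case $q=p_c$ is \cite{KN}, and the exponential factor is from \cite{CHS,HMS}. We also use the Harris and van den Berg--Kesten (BK) inequalities and Russo's formula, see \cite{Gri}, and the tree-graph inequalities of Aizenman and Newman \cite{AN}. The latter imply that for $p\le p_c$ and $\Lambda\subset\Z^d$,
\begin{equation}\label{eq:tree3}
\Prob[x,y,z\text{ are connected within }\Lambda]\le\sum_{u\in\Lambda}\tau(x-u)\tau(y-u)\tau(z-u),
\end{equation}
\begin{multline}\label{eq:tree4}
\Prob[y^1,\dots,y^4\text{ are connected}]\\
\le\sum_{\{i,j\},\{k,l\}}\ \sum_{u,u'}\tau(y^i-u)\tau(y^j-u)\tau(u-u')\tau(y^k-u')\tau(y^l-u'),
\end{multline}
where the first sum in \eqref{eq:tree4} runs over the three pairings of $\{1,2,3,4\}$.

\subsection{Changing the parameter}
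The following two lemmas are proved in Appendix~\ref{sec:app}. The first says that a change of $p$ by $\e$ is not felt below the scale $\e^{-1/2}$.

\begin{lemma}\label{L:window}
There are $c_*>0$ and $\e_0\in(0,p_c/2]$, depending only on $d$, such that the following holds for $0<\e\le\e_0$. Set $p=p_c+\e$, $q=p_c-\e$ and $\ell=\lfloor c_*\e^{-1/2}\rfloor$. Then $\ell\ge2$, and:
\begin{enumerate}[\rm(i)]
\item $\tau_q(x)\gtrsim g_2(x)$ for $|x|\le\ell$.
\item $\pi_p(t)\lesssim t^{-2}$ for $0<t\le2\ell$.
\item Use the parameter $p$ on the edges with both ends in $B_{2\ell}$, and $q$ on all other edges. Then for every $t$, the origin is joined to $\{|x|\ge t\}$ with probability at most $2\pi_q(t-2\ell)$.
\end{enumerate}
\end{lemma}

\noindent The second says that opening whole segments of a fixed length costs, up to a constant factor, no more than opening single edges.

\begin{lemma}\label{L:bridge}
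Let $r\ge1$ be an integer, and let $\sigma>0$ be such that $p:=p_c+rp_c^{-r}\sigma\le\frac12$. Mark the vertices of $\Z^d$ with probability $\sigma$, independently of each other and of the edges. Let $\omega^+$ consist of the $p_c$-open edges together with the $r$ edges of the segment $[y,y+r\ee_1]$ for every marked $y$. Then $\omega^+$ is stochastically dominated by the set of $p$-open edges.
\end{lemma}

\subsection{Corrector and homogenized coefficient}
The infimum in \eqref{eq:ahom} does not change if $\phi$ may be any stationary function of the labels. Indeed, taking the conditional expectation given $\ba$ does not increase the energy. Hence $\ah$ is nondecreasing in $p$ as well as in $\lambda$. By truncation, one may also restrict the infimum to bounded $\phi$. Since $\expec{\nabla\phi}=0$,
\begin{equation}\label{eq:split}
\lambda\big(1+\expec{|\nabla\phi|^2}\big)\le\En_{p,\lambda}(\phi)\le\En_{p,0}(\phi)+\lambda\big(1+4d\expec{\phi^2}\big).
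\end{equation}
In particular $\lambda\le\ah(p,\lambda)\le1$, and $\ah(p,0)=\lim_{\lambda\downarrow0}\ah(p,\lambda)$. For $\lambda>0$ the gradients of any minimizing sequence converge in $L^2$. Their limit is the gradient $\nabla\phi_1$ of the corrector in the direction $\ee_1$.

\section{Proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:1}}\label{sec:main}

\subsection*{Structure of the proof}
In Steps~1 and~2 we prove the upper bound with explicit test fields. The test potential is constant along open edges outside a backbone of density $\e^2$, and has slope $\e^{1/2}$ on it. In Step~3 we turn disjoint crossings into a lower bound by the Cauchy--Schwarz inequality. Both uses of the backbone follow the line of \cite{CC}. In Step~4 we obtain the logarithm by testing with a charge distribution that is neutral on each cluster. We use \eqref{eq:flow} in Step~3. Its proof, in Section~\ref{sec:flow}, is independent of the present section.

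\subsection*{Proof of Theorem~\ref{th:main}}
For a stationary field $\phi$ we write $\psi(x)=x_1+\phi(x)$, so that $\nabla\psi=\ee_1+\nabla\phi$.

\step1{Upper bound below the threshold.}
We claim that
\begin{equation}\label{eq:up1}
\ah(p,\lambda)\lesssim\lambda\ln\tfrac1{p_c-p}\qquad\text{for }p<p_c.
\end{equation}
Let $\phi(x)$ be the maximum of $y_1-x_1$ over the points $y$ of the cluster of $x$. Then $\psi$ is constant on clusters, so $\En_{p,0}(\phi)=0$. By Lemma~\ref{L:arm}, $\expec{\phi^2}\lesssim\sum_{t\ge1}t\,\pi_p(t)\lesssim\ln\frac1{p_c-p}$. The claim follows from \eqref{eq:split}.

\step2{Upper bound above the threshold.}
We claim that
\begin{equation}\label{eq:up2}
\ah(p_c+\e,\lambda)\lesssim\e^3+\lambda\ln\tfrac1\e\qquad\text{for }0<\e\le\e_0.
\end{equation}
Let $p,q,\ell$ be as in Lemma~\ref{L:window}. We call $x$ a \emph{backbone vertex} if two edge-disjoint $p$-open paths lead from $x$ to distance at least $\ell$ from $x$. By the BK inequality and Lemma~\ref{L:window}(ii),
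\begin{equation}\label{eq:backbone}
\Prob[x\text{ is a backbone vertex}]\le\pi_p(\ell)^2\lesssim\e^2.
\end{equation}
A backbone edge is an edge between two backbone vertices. Let $D(x,y)$ be the least number of backbone edges on a $p$-open path from $x$ to $y$, with $D(x,y)=\infty$ if there is no such path. For a constant $K_0$ to be chosen, set
$$\phi(x):=\sup_y\big(y_1-x_1-K_0\sqrt\e\,D(x,y)\big)\ \ge0.$$

We first estimate the tail of $\phi$. For $0<t\le6\ell$ we have $\Prob[\phi(0)>t]\le\pi_p(t/3)\lesssim t^{-2}$. Now let $t>6\ell$ and suppose that $\phi(0)>t$. Then there is a self-avoiding $p$-open path from $0$ to some $y$, with $n$ backbone edges, such that $y_1>t+K_0\sqrt\e\,n$. Let $x'$ be its first vertex with $|x'|=2\ell$, and $y'$ its last vertex with $|y'-y|=2\ell$. Since $|y|>4\ell$, the vertex $x'$ comes before $y'$.

Every vertex of the path from $x'$ to $y'$ is at distance at least $\ell$ from one of $0,x'$, and also from one of $y',y$. It is therefore a backbone vertex. So the path stays in $B_{2\ell}$ up to $x'$, and then reaches $y'$ in at most $n$ steps, where $|y'|\ge t-2\ell+K_0\sqrt\e\,n$.

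Let $E_j$ be the event that such a path exists with $\lfloor\e n\rfloor=j$, and on $E_j$ select one by a fixed rule. Given the set of $p$-open edges, its part from $x'$ to $y'$ is $q$-open with probability at least $(q/p)^{(j+1)/\e}\ge e^{-C_0(j+1)}$, with $C_0=C_0(d)$. If this happens, $0$ is joined to $y'$ in the configuration of Lemma~\ref{L:window}(iii). We choose $K_0=2C_0/c_0$. Since $t-4\ell\ge t/3$, Lemma~\ref{L:arm} gives
$$\Prob[\phi(0)>t]\le\sum_{j\ge0}\Prob[E_j]\le\sum_{j\ge0}2e^{C_0(j+1)}\pi_q\big(\tfrac t3+K_0j\e^{-1/2}\big)\lesssim t^{-2}e^{-c_0\sqrt\e\,t/3}.$$
Hence $\phi$ is finite and $\expec{\phi^2}\lesssim\ln\frac1\e$.

The function $\psi(x)=\sup_y(y_1-K_0\sqrt\e\,D(x,y))$ changes by at most $K_0\sqrt\e$ along an open backbone edge. It does not change along any other open edge. By \eqref{eq:backbone}, $\En_{p,0}(\phi)\lesssim\e^3$, and \eqref{eq:up2} follows from \eqref{eq:split}.

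\step3{Lower bound from disjoint crossings.}
We claim that for $p=p_c+\e>p_c$,
\begin{equation}\label{eq:CC}
\limsup_{R\uparrow\infty}R^{1-d}\expec{\Phi_R}\lesssim\e\,\ah(p,0)^{1/2}.
\end{equation}
Choose $\Phi_R$ edge-disjoint self-avoiding open crossings of the cube, and let $\Gamma$ be the set of their edges. If $\e\le\e_0$, every vertex $x$ on them with $\ell\le x_1\le R-\ell$ is a backbone vertex. By \eqref{eq:backbone},
$$\limsup_{R\uparrow\infty}R^{-d}\expec{\#\Gamma}\lesssim\e^2.$$
For $\e>\e_0$ this bound is trivial. Let $\phi$ be stationary and bounded. Along each crossing, $\psi$ increases by at least $R-2\|\phi\|_\infty$. We sum over the crossings, take the expectation, and use the Cauchy--Schwarz inequality and stationarity:
$$(R-2\|\phi\|_\infty)\expec{\Phi_R}\le\expec{\#\Gamma}^{1/2}\big((R+1)^d\,\En_{p,0}(\phi)\big)^{1/2}.$$
Dividing by $R^d$, letting $R\uparrow\infty$ and then minimizing over $\phi$, we obtain \eqref{eq:CC}.

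By \eqref{eq:flow}, the left-hand side of \eqref{eq:CC} is $\gtrsim\e^{5/2}$. Therefore
\begin{equation}\label{eq:low1}
\ah(p,\lambda)\ge\ah(p,0)\gtrsim(p-p_c)_+^3.
\end{equation}

\step{4a}{The polarization of finite clusters.}
In this step and the next we show that for $0<\e\le\e_0$, all $p\ge p_c-\e$ and all stationary $\phi$ with finite second moment,
\begin{equation}\label{eq:pol}
\ln\tfrac1\e\lesssim\e^{-d}\,\En_{p,0}(\phi)^{1/2}+\big(\ln\tfrac1\e\big)^{1/2}\expec{|\nabla\phi|^2}^{1/2}.
\end{equation}
Let $q=p_c-\e$, and let $\ell$ be as in Lemma~\ref{L:window}, so that $\ln\ell\sim\ln\frac1\e$. In both steps the connections $x\leftrightarrow y$ and the cluster $C(0)$ of the origin refer to $q$-open edges. Set
$$\chi(y):=\frac{y_1}{|y|^4}\mathbf 1_{0<|y|\le\ell},\qquad\rho(x):=\sum_y\chi(y-x)\mathbf 1_{x\leftrightarrow y}.$$
The field $\rho$ is stationary and bounded. Since $\chi$ is odd, $\expec\rho=0$, and stationarity gives
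\begin{equation}\label{eq:ident}
\sum_y\chi(y)y_1\tau_q(y)=\Big\langle\sum_y\chi(y)\mathbf 1_{0\leftrightarrow y}\big(\psi(y)-\psi(0)\big)\Big\rangle+2\expec{\rho\,\phi}.
\end{equation}
By Lemma~\ref{L:window}(i), the left-hand side is $\gtrsim\ln\ell$.

For the first term on the right, let $J(z)$ be the sum of $|\nabla_i\psi(z)|$ over those $i$ for which $\{z,z+\ee_i\}$ is $q$-open. Then $\expec{J^2}\le d\,\En_{p,0}(\phi)$, and $|\psi(y)-\psi(0)|\le\sum_{z\in C(0)}J(z)$ for $y\in C(0)$. As $|\chi|\le1$, this term is at most
$$\Big\langle\#C(0)\sum_{z\in C(0)}J(z)\Big\rangle=\expec{(\#C(0))^2J(0)}\le\expec{(\#C(0))^4}^{1/2}\expec{J^2}^{1/2}\lesssim\e^{-d}\,\En_{p,0}(\phi)^{1/2}.$$
The identity holds by stationarity. For the last inequality we bounded $\#C(0)$ by the volume of the smallest cube $B_t$ containing $C(0)$ and used Lemma~\ref{L:arm}.

For the second term, let $G_T$ be the Green's function of $T^{-1}+\nabla^*\nabla$ on $\Z^d$. It is summable, and $0\le G_T\lesssim g_2$ uniformly in $T$. The stationary field $\zeta=G_T*\rho$ satisfies
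$$\expec{\rho\,\phi}=T^{-1}\expec{\zeta\phi}+\expec{\nabla\zeta\cdot\nabla\phi}\le\expec{\rho\,\zeta}^{1/2}\big(T^{-1}\expec{\phi^2}+\expec{|\nabla\phi|^2}\big)^{1/2}.$$
We let $T\uparrow\infty$. Then \eqref{eq:pol} follows from \eqref{eq:ident} once we have shown
\begin{equation}\label{eq:H-1}
\sum_xg_2(x)\,|\expec{\rho(0)\rho(x)}|\lesssim\ln\ell.
\end{equation}

\step{4b}{Proof of \eqref{eq:H-1}.}
The covariance of $\mathbf 1_{0\leftrightarrow y}$ and $\mathbf 1_{x\leftrightarrow y'}$ is nonnegative by the Harris inequality. If both events occur and the four points are not all connected, then the events occur disjointly. By the BK inequality the covariance is thus at most the probability that $0,y,x,y'$ are connected. So the left-hand side of \eqref{eq:H-1} is at most
\begin{equation}\label{eq:four}
\sum_{x,y,y'}g_2(x)\,|\chi(y)|\,|\chi(y'-x)|\;\Prob[0,y,x,y'\text{ are connected}].
\end{equation}
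We have
$$|\chi|*g_2\lesssim\Theta,\qquad\text{where }\Theta(z):=\frac1{1+|z|}\min\Big\{1,\frac\ell{1+|z|}\Big\}.$$
For $|z|\le2\ell$ this follows from $|\chi|\lesssim g_{d-3}$ and \eqref{eq:conv}. For $|z|>2\ell$ the convolution is $\lesssim\ell^{d-3}|z|^{2-d}\le\ell|z|^{-2}$. We insert \eqref{eq:tree4} into \eqref{eq:four} and sum over $y$ and $y'$. Up to constants, the three pairings give
\begin{align*}
\Sigma_1&=\sum_{x,u,u'}g_2(x)\,g_2(u)\,g_2(u-u')\,g_2(x-u')\ \Theta(u)\,\Theta(x-u'),\\
\Sigma_2&=\sum_{x,u,u'}g_2(x)\,g_2(u)\,g_2(u-u')\,g_2(x-u')\ \Theta(u')\,\Theta(x-u),\\
\Sigma_3&=\sum_{x,u,u'}g_2(x)\,g_2(u)\,g_2(x-u)\,g_2(u-u')\ \Theta(u')\,\Theta(x-u').
\end{align*}
Since $g_2\Theta\le g_1$ and $d>6$, we have $\Sigma_1\le(g_2*g_1*g_2*g_1)(0)\lesssim1$. In the other two sums we bound the product of the two factors $\Theta$ by the mean of their squares. In $\Sigma_2$ these factors sit on the two diagonals of the quadrilateral $0,u,u',x$. Therefore
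$$\Sigma_2\le\sum_z(g_2*g_2)(z)^2\,\Theta(z)^2\lesssim\sum_z(1+|z|)^{6-2d}\lesssim1.$$
Finally, $\Sigma_3\le(g_2*g_2*g_2)(0)\,\sup(g_2*\Theta^2)$. Both $g_2$ and $\Theta$ are nonincreasing in $|z|$, so $g_2(u-z)\Theta^2(z)\le(g_2\Theta^2)(z)+(g_2\Theta^2)(u-z)$. Hence $\Sigma_3\lesssim\sum_z(g_2\Theta^2)(z)\lesssim\ln\ell$. This proves \eqref{eq:H-1}, and with it \eqref{eq:pol}.

\step5{Conclusion.}
Set $\bar\e=|p-p_c|+\lambda^{1/3}\le2$. We begin with the upper bound. If $p<p_c-\lambda^{1/3}$, then $\bar\e\le2(p_c-p)$, and \eqref{eq:up1} suffices. Otherwise $\bar\e^3\lesssim(p-p_c)_+^3+\lambda$. If $0<\bar\e\le\e_0$, we use $p\le p_c+\bar\e$, monotonicity, and \eqref{eq:up2} with $\e=\bar\e$. If $\bar\e=0$, we let $\e\downarrow0$ in \eqref{eq:up2}. If $\bar\e>\e_0$, we use $\ah\le1$.

In view of \eqref{eq:low1}, it remains to bound $\ah$ from below by the logarithmic term when $\lambda>0$. Set $\e=\max\{|p-p_c|,\lambda^{1/(2d)}\}\le1$. If $\e\le\e_0$, then \eqref{eq:pol}, \eqref{eq:split} and $\e^{-d}\le\lambda^{-1/2}$ give $\En_{p,\lambda}(\phi)\gtrsim\lambda\ln\frac1\e$ for every $\phi$. Since also $\ah\ge\lambda$, in all cases
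$$\ah(p,\lambda)\gtrsim\lambda\big(1+\ln\tfrac1\e\big)\gtrsim\lambda\ln\tfrac3{\bar\e}.$$
The last inequality holds because $\e\lesssim\bar\e^{\,3/(2d)}$.
\qed

\subsection*{Proof of Corollary~\ref{cor:1}}
The limit in \eqref{eq:s} exists because $\lambda^{-1}\En_{p,\lambda}$ is monotone in $\lambda$. So \eqref{eq:t}--\eqref{eq:u} are special cases of \eqref{eq:main}. The upper bound on the corrector follows from \eqref{eq:u} and \eqref{eq:split}. The lower bound is trivial unless $\lambda$ is small. In that case we apply \eqref{eq:pol}, with $p=p_c$ and $\e=\lambda^{1/(4d)}$, along a minimizing sequence for $\En_{p_c,\lambda}$. By \eqref{eq:u} the first term on the right is $\lesssim1$ in the limit, so $\expec{|\nabla\phi_1|^2}\gtrsim\ln\frac1\lambda$.
\qed

\section{Proofs of Theorem~\ref{th:flow} and Corollary~\ref{cor:slab}}\label{sec:flow}

\subsection*{Structure of the proof and an auxiliary estimate on one cluster}
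We work at a scale $L\sim\e^{-1/2}$ with the configuration $\omega^+$ of Lemma~\ref{L:bridge}. From a point, called a seed, we explore a critical cluster in the complement of what has been explored before. With probability of order $L^{-2}$ it has about $L^4$ vertices. Its marked segments then lead to a large multiple of $L^2$ new seeds. This branching mechanism is supercritical as long as the explored set generates a small Newtonian potential at the seeds. We shall run it with a small multiple of $L^{d-6}$ large clusters per cube of side $L$, in such a way that it fails in a given cube with probability $\exp(-cL^{d-6})$. The cubes are combined by dynamic renormalization, as in \cite{GM}.

To pass from one crossing to many, we discard each explored cluster with probability $\frac12$. A cut with few edges would then have a good chance of stopping the exploration. This is a variant of the argument of Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. We attach the coins to the steps of the exploration, because attaching them to edges would lose a factor $\ln\frac1\e$.

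The next lemma describes a single cluster and is proved in Appendix~\ref{sec:app}. A new seed is placed at a fixed large distance from the point of the cluster that produces it, so that the relevant triangle diagram is small. This device goes back to \cite{AN,BA}, see also \cite{KN}.

\begin{lemma}\label{L:one}
There are integers $M\ge5$, $r\ge1$ and numbers $\delta,c_1\in(0,1)$, depending only on $d$, with the following property. Let $v=r\ee_1$, let $L\ge2r$ be an integer, and let $2L\le|x|\le4L$. Let $S\subset B_{ML}$ and $H\subset B_L$ be deterministic sets with
$$\sum_{z\in S}g_2(x-z)\le\delta,\qquad\#H\le c_1L^d.$$
Let $\Cl$ be the set of vertices joined to $x$ by $p_c$-open paths within $B_{ML}\setminus S$, and set
\begin{equation}\label{eq:Z}
Z:=\Big\{y\in\Cl:\ y+v\in B_L\setminus H,\ \ \sum_{z\in\Cl}g_2(y+v-z)\le\tfrac\delta4\Big\}.
\end{equation}
Then $\Prob[\#Z\ge c_1L^4]\ge c_1L^{-2}$.
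\end{lemma}

\noindent The lemma requires nothing of the forbidden set $H$ except small volume. For this reason the quality of the seeds will not deteriorate from one generation to the next.

\subsection*{Proof of Theorem~\ref{th:flow}}
Steps~1 and~2 define the exploration. Step~3 contains bounds that hold for every realization. In Steps~4 and~5 we estimate the probability of failure in one cube, and in Steps~6 and~7 we deduce the theorem.

\step1{Parameters.}
Let $M,r,\delta,c_1,v$ be as in Lemma~\ref{L:one}. We use two small parameters $\kappa\in(0,1)$ and $\eta\in(0,\kappa^2]$, and an integer $L\ge L_0$. The numbers $\kappa$, $\eta$ and $L_0$ are chosen in this order and depend only on $d$. In Steps~1--5 the constants in $\lesssim$ do not depend on them. Set
\begin{equation}\label{eq:param}
K=\Big\lceil\frac{128}{c_1}\Big\rceil,\qquad k=KL^2,\qquad N=\lfloor\eta L^{d-6}\rfloor,\qquad n=Nk,\qquad\sigma=\frac{4K}{c_1L^2}.
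\end{equation}
Thus $n\lesssim\eta L^{d-4}$, and $N$ is as large as we wish if $L_0$ is large. For $A\subset\Z^d$ we define the truncated potentials
$$U_A(x)=\sum_{z\in A,\ |z-x|\le2ML}g_2(x-z),\qquad V_A(x)=\sum_{z\in A,\ |z-x|\le4ML}g_4(x-z).$$
By Lemma~\ref{L:two} and \eqref{eq:conv} there is $C_1\ge1$, independent of $\kappa$ and $L$, such that
\begin{equation}\label{eq:C1}
\sum_{z\in B_{ML}}\tau(x-z)\big(L^{-2}+\kappa^{-1}U_A(z)\big)\le C_1\qquad\text{if }x\in B_{ML}\text{ and }V_A(x)\le\kappa.
\end{equation}
We set $b=4C_1L^2/c_1$ and note that
\begin{equation}\label{eq:b}
C_1n/b=c_1KN/4\ge N\ge1.
\end{equation}
Points $\zz\in\Z^2$ are called \emph{sites}. To a site we attach the cubes
$$Q_\zz=3L(\zz,0)+B_L,\qquad\Lambda_\zz=3L(\zz,0)+B_{ML}.$$

\step2{The exploration.}
There are three independent sources of randomness: the $p_c$-open edges, marks of density $\sigma$ on the vertices, and a sequence of fair coins. The first two define $\omega^+$ as in Lemma~\ref{L:bridge}. The exploration takes place on a set of sites $\Gr\subset\Z^2$ and starts from a finite subset $\Gr_0$. It updates a set $S\subset\Z^d$ of \emph{explored vertices} and the set $Y\subset\Z^d$ of all \emph{seeds} created so far. All choices are made according to fixed orderings.

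\smallskip\noindent\emph{Start.} The set $S$ is empty, and the sites of $\Gr_0$ are declared \emph{good}. Each $\zz\in\Gr_0$ receives $4n$ seeds in $Q_\zz\cap\Delta\Z^d$, where $\Delta=\lfloor L(4n)^{-1/d}\rfloor$. This is possible since $\Delta\ge1$ for large $L$. At this moment every seed $y$ satisfies
\begin{equation}\label{eq:initial}
V_{Y\setminus\{y\}}(y)\lesssim L^4\Delta^{-d}\lesssim\eta\le\kappa^2.
\end{equation}

\smallskip\noindent\emph{Tests.} As long as some untested site $\zz\in\Gr\setminus\Gr_0$ has a good nearest neighbor $\zz'$, we choose such a pair and \emph{test} $\zz$. To this end we take a set $X$ of $n$ seeds of $\zz'$ which have not been taken before. This is possible since every good site has $4n$ seeds. We go through the seeds $x\in X$ one at a time. We call $x$ \emph{fit} if, when its turn comes,
$$U_S(x)\le\delta\qquad\text{and}\qquad V_{Y\setminus\{x\}}(x)\le\kappa.$$
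An unfit seed is skipped. From a fit seed we make an attempt, as follows.

\smallskip\noindent\emph{Attempts.} With the current sets $S$ and $Y$, define
$$H=\{y\in Q_\zz:\ U_S(y)>\tfrac\delta4\ \text{ or }\ V_Y(y)>\kappa^2\},\qquad w(A)=\sum_{z\in A}\big(L^{-2}+\kappa^{-1}U_{Y\setminus\{x\}}(z)\big).$$
Let $\Cl$ be the $p_c$-open cluster of $x$ within $\Lambda_\zz\setminus S$. We accept its vertices one by one, starting with $x$, and inspect only edges incident to vertices already accepted. If accepting the next vertex would raise the weight $w$ of the accepted set above $b$, we do not accept it and the attempt is \emph{aborted}. Let $\Cl'\subset\Cl$ be the accepted set. We call $w(\Cl')\le b$ the \emph{cost} of the attempt. The attempt is aborted exactly when $w(\Cl)>b$; otherwise $\Cl'=\Cl$.

Let $Z\subset\Cl$ be given by \eqref{eq:Z} with $Q_\zz$ in place of $B_L$, and let $Z^*$ be the set of marked points of $Z$. We inspect these marks only if the attempt is not aborted. In all cases we add $\Cl'$ to $S$ and then toss the next coin. The attempt is \emph{successful} if it is not aborted, the coin shows heads, and
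\begin{equation}\label{eq:success}
\#Z^*\ge k,\qquad\sum_{y,y'\in Z^*,\ y\ne y'}g_4(y-y')\le\kappa^2k.
\end{equation}
In that case the first $k$ points of $Z^*+v$ become seeds of $\zz$ and are added to $Y$. They differ from all earlier seeds, since they lie outside $H$ and $\kappa<1$.

\smallskip\noindent\emph{End of a test.} After $4N$ successful attempts the test stops and $\zz$ is declared good; it then has $4n$ seeds. The test stops earlier, and $\zz$ is declared \emph{bad}, if the sum of its costs exceeds $3C_1n$ or if $X$ is exhausted.

\smallskip\noindent We record three consequences of the construction.
\begin{enumerate}[(P1)]
\item The sets $\Cl'$ of different attempts are disjoint.
\item Every inspected edge has an endpoint in $S$, and every inspected mark lies in $S$. Hence, given the history before an attempt, the edges with no endpoint in $S$, the marks outside $S$ and the remaining coins have their original joint law.
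\item Every seed is joined to an initial seed by a path of $\omega^+$ in $\bigcup_{\zz\in\Gr}\Lambda_\zz$. This path uses only edges with both ends in the set $\Cl'$ of a successful attempt, and segments $[y,y+v]$ with $y$ in such a set.
\end{enumerate}

\step3{Deterministic bounds.}
We claim that $\kappa$ and $\eta$ can be chosen such that, for every realization,
\begin{gather}
\text{in each test at most $n/2$ seeds are found unfit},\label{eq:fit}\\
\text{in each attempt }\#H\le c_1L^d.\label{eq:H}
\end{gather}
By \eqref{eq:b}, the total cost of a test is at most $3C_1n+b\le4C_1n$. Hence the test of $\zz$ adds at most $4C_1nL^2$ vertices to $S$, all in $\Lambda_\zz$. It adds at most $4n$ seeds to $Y$, all in $Q_\zz$. Each site is tested at most once, and any translate of $B_{5ML}$ meets $\lesssim1$ of the cubes $\Lambda_\zz$. So at all times, any translate of $B_{5ML}$ contains $\lesssim nL^2$ points of $S$ and $\lesssim n$ points of $Y$.

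We first consider the condition on $U$ for the seeds $X\subset Q_{\zz'}$ of a test. Just after its creation a seed $x$ satisfies $U_S(x)\le\delta/2$, by the definitions of $H$ and $Z$. For an initial seed the value is $0$. A later attempt from a seed $x'\neq x$ raises $U_S(x)$ by $U_{\Cl'}(x)$. By the symmetry of the kernel,
$$\sum_{x\in Y\setminus\{x'\}}U_{\Cl'}(x)=\sum_{z\in\Cl'}U_{Y\setminus\{x'\}}(z)\le\kappa\,w(\Cl').$$
Only $\lesssim1$ tests can affect the potential $U_S$ on $Q_{\zz'}$. So the increments of $U_S(x)$ between the creation of $x$ and its turn, summed over $x\in X$, are $\lesssim\kappa n$. The number of seeds of $X$ found with $U_S(x)>\delta$ is therefore $\lesssim\kappa n$.

For the condition on $V$, let $Y'$ be the set of all seeds ever created within distance $4ML$ of $Q_{\zz'}$. We have
\begin{equation}\label{eq:energy}
\sum_{y\in Y'}V_{Y'\setminus\{y\}}(y)\lesssim\kappa^2n.
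\end{equation}
Indeed, this is a sum over pairs of seeds, which are of three kinds. Pairs of initial seeds contribute $\lesssim\kappa^2n$ by \eqref{eq:initial}. Pairs created in the same attempt contribute at most $\kappa^2k$ per attempt by \eqref{eq:success}, and $\lesssim N$ successful attempts are involved. Any other pair is charged to its younger member $y$. Since $y$ was created outside $H$, the total charge of $y$ is at most $2\kappa^2$. This proves \eqref{eq:energy}. It follows that the number of seeds of $X$ found with $V_{Y\setminus\{x\}}(x)>\kappa$ is $\lesssim\kappa n$. We now fix $\kappa$ so small that \eqref{eq:fit} holds.

Finally, the local bounds on $S$ and $Y$ and \eqref{eq:conv} give
$$\sum_{y\in Q_\zz}\big(U_S(y)+V_Y(y)\big)\lesssim nL^2\cdot L^2+n\cdot L^4\lesssim\eta L^d.$$
Hence $\#H\lesssim\kappa^{-2}\eta L^d$. We fix $\eta\le\kappa^2$ so small that \eqref{eq:H} holds.

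\step4{A single attempt.}
We claim that for $L\ge L_0$, conditionally on the history before an attempt,
\begin{equation}\label{eq:attempt}
\expec{w(\Cl')}\le C_1,\qquad\Prob[\text{the attempt is successful}]\ge\tfrac18c_1L^{-2}.
\end{equation}
We use (P2) throughout. Since $x$ is fit, \eqref{eq:C1} gives $\expec{w(\Cl)}\le C_1$, which implies the first bound. By Markov's inequality the attempt is aborted with probability at most $C_1/b=\frac14c_1L^{-2}$.

The distance from $x$ to the center of $Q_\zz$ lies between $2L$ and $4L$. Moreover $\sum_{z\in S\cap\Lambda_\zz}g_2(x-z)\le U_S(x)\le\delta$, and \eqref{eq:H} holds. So Lemma~\ref{L:one} applies after a translation. With probability at least $\frac34c_1L^{-2}$, the attempt is thus not aborted and $\#Z\ge c_1L^4$. Given the edges, $\#Z^*$ is then binomial with mean at least $\sigma c_1L^4=4k$. By Chebyshev's inequality it is at least $k$ with probability at least $\frac23$. Hence, with probability at least $\frac12c_1L^{-2}$, the attempt is not aborted and the first condition in \eqref{eq:success} holds.

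For the second condition we use that $g_4(y-y')\lesssim L^{3/2}g_{5/2}(y-y')$ for $y,y'\in Z$. By \eqref{eq:tree3}, \eqref{eq:conv} and $2+2+\frac52<d$,
$$\Big\langle\sum_{y\ne y'\in Z^*}g_4(y-y')\Big\rangle\lesssim\sigma^2L^{3/2}\sum_{u\in\Lambda_\zz}g_2(x-u)\,(g_2*g_{5/2}*g_2)(0)\lesssim L^{-1/2}.$$
So the second condition fails with probability $\lesssim\kappa^{-2}L^{-5/2}$. This is at most $\frac14c_1L^{-2}$ if $L_0$ is large. The coin contributes a factor $\frac12$, and \eqref{eq:attempt} follows.

\step5{A single test.}
We claim that for every deterministic finite set $\mathcal A\subset\Gr$,
\begin{equation}\label{eq:bad}
\Prob[\text{all sites of $\mathcal A$ are declared bad}]\le(2e^{-N})^{\#\mathcal A}.
\end{equation}
By successive conditioning it suffices to show that, given the history before a test, its site is declared bad with probability at most $2e^{-N}$. Let $w_i\in[0,b]$ be the cost of the $i$-th attempt of the test, and $I_i$ the indicator of its success. By \eqref{eq:attempt} and the inequality $e^t\le1+2t$ on $[0,1]$, the processes
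$$\exp\Big(\sum_{i\le j}\frac{w_i-2C_1}b\Big)\qquad\text{and}\qquad2^{-\sum_{i\le j}I_i}\exp\Big(\frac{c_1j}{16L^2}\Big),$$
stopped at the end of the test, are nonnegative supermartingales in $j$ with initial value $1$.

There are at most $n$ attempts. If the total cost exceeds $3C_1n$, the first process therefore ends above $\exp(C_1n/b)\ge e^N$, by \eqref{eq:b}. If $X$ is exhausted with fewer than $4N$ successes, then at least $n/2$ attempts were made, by \eqref{eq:fit}. The second process then ends above $2^{-4N}\exp(c_1KN/32)\ge e^N$. By Markov's inequality each of these two events has probability at most $e^{-N}$.

\step6{Disjoint crossings of a plate.}
Let $R\ge6ML$ and $m=\lfloor R/(6L)\rfloor\ge M$. Consider the plate
$$P=\{L,\dots,L+R\}\times\{(3-M)L,\dots,(3-M)L+R\}\times\{-ML,\dots,ML\}^{d-2}.$$
Let $\Phi^+$ be the maximal number of edge-disjoint paths of $\omega^+$ in $P$ that join the two faces orthogonal to $\ee_1$. We claim that
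\begin{equation}\label{eq:plate}
\big\langle2^{-(r+1)\Phi^+}\big\rangle\le e^{-Nm/2}.
\end{equation}
We run the exploration on $\Gr=\{0,\dots,4m\}\times\{1,\dots,m\}$, with the left column as $\Gr_0$. We say that it \emph{fails} if no site of the right column is declared good.

At the end of the exploration, every neighbor in $\Gr$ of a good site is good or bad. So if the exploration fails, every nearest-neighbor path in $\Gr$ from the left to the right column contains a bad site. By planar duality, the bottom and top rows are then joined by a self-avoiding path of bad sites in which diagonal steps are allowed. There are at most $(4m+1)8^m$ choices for its first $m$ sites. By \eqref{eq:bad}, for $N\ge9$,
\begin{equation}\label{eq:Peierls}
\Prob[\text{the exploration fails}]\le(4m+1)(16e^{-N})^m\le e^{-Nm/2}.
\end{equation}

We now bound the same probability from below. Fix all edges and all marks, so that only the coins are random. By Menger's theorem there is a set $F$ of $\Phi^+$ edges that meets every crossing of $P$ in $\omega^+$. Let $F'$ consist of one endpoint of each edge of $F$, and of all $y$ such that $[y,y+v]$ contains an edge of $F$. Then $\#F'\le(r+1)\Phi^+$. Call an attempt \emph{critical} if its set $\Cl'$ meets $F'$. By (P1) there are at most $(r+1)\Phi^+$ critical attempts. Whether an attempt is critical is decided before its coin is tossed. Hence, with probability at least $2^{-(r+1)\Phi^+}$, the coins of all critical attempts show tails.

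On this event the exploration fails. Otherwise (P3) would give a path of $\omega^+$ that avoids $F$ and leads from $\{x_1\le L\}$ to $\{x_1\ge(12m-1)L\}$ within $\bigcup_{\zz\in\Gr}\Lambda_\zz$. Since $(3m-3+2M)L\le R\le(12m-2)L$, this path would contain a crossing of $P$, which contradicts the choice of $F$. Averaging over the edges and marks, we obtain
$$\big\langle2^{-(r+1)\Phi^+}\big\rangle\le\Prob[\text{the exploration fails}].$$
Together with \eqref{eq:Peierls} this is \eqref{eq:plate}.

\step7{Conclusion.}
By Lemma~\ref{L:bridge} and \eqref{eq:param} there is $C_2=C_2(d)$ such that, for $L\ge L_0$,
\begin{equation}\label{eq:dom}
\omega^+\text{ is dominated by the $p$-open edges whenever }p\ge p_c+C_2L^{-2}.
\end{equation}
Given $p=p_c+\e$, choose $L=\max\{L_0,\lceil(C_2/\e)^{1/2}\rceil\}\sim\e^{-1/2}$, and let $R\ge6ML$. The number of disjoint crossings is an increasing function of the configuration. So \eqref{eq:plate} also holds for the $p$-open crossings of $P$.

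The cube $\{0,\dots,R\}^d$ contains $\gtrsim(R/L)^{d-2}$ disjoint translates of $P$. Their numbers of crossings are independent, and their sum is at most $\Phi_R$. Since
$$Nm\,(R/L)^{d-2}\gtrsim L^{d-6}(R/L)^{d-1}\sim\e^{5/2}R^{d-1},$$
we obtain $\langle2^{-(r+1)\Phi_R}\rangle\le\exp(-c'\e^{5/2}R^{d-1})$ with $c'=c'(d)>0$. Markov's inequality yields \eqref{eq:flow}.

The bound \eqref{eq:flow-upper} follows from \eqref{eq:CC} and \eqref{eq:up2} with $\lambda=0$, neither of which relies on \eqref{eq:flow}. For $\e>\e_0$ it is trivial.
\qed

\subsection*{Proof of Corollary~\ref{cor:slab}}
For the upper bound we may assume that $L:=\lfloor W/(2M)\rfloor\ge L_0$. We run the exploration with $\Gr=\Z^2$ and $\Gr_0=\{0\}$. It stays in a translate of $\mathbb S_W$. If it stops, the origin is surrounded by a circuit of bad sites in which diagonal steps are allowed. By \eqref{eq:bad} this has probability at most $\sum_{j\ge4}j(16e^{-N})^j<1$. If it does not stop, it creates infinitely many seeds. By (P3), one of the $4n$ initial seeds then lies in an infinite cluster of $\omega^+$ in the slab. By \eqref{eq:dom}, $p_c(\mathbb S_W)\le p_c+C_2L^{-2}$.

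For the lower bound, Lemma~\ref{L:two} gives $\sum_{z\in\mathbb S_W}\tau(x-z)\lesssim W^2$ for $x\in\mathbb S_W$. Split a self-avoiding $(p_c+\e)$-open path at its edges that are not $p_c$-open, and use the BK inequality as in \eqref{eq:pieces} below. This bounds the mean size of a cluster in the slab by $CW^2\sum_{j\ge0}(C\e W^2)^j$, with $C=C(d)$. The series converges if $\e<1/(CW^2)$.
\qed

\appendix

\section{Proofs of the auxiliary lemmas}\label{sec:app}

\subsection{Proof of Lemma~\ref{L:window}}
For $q\le\frac12$ and $q'>q$, the set of $q'$-open edges has the law of the union of the $q$-open edges and an independent Bernoulli set of \emph{extra} edges. The density of the extra edges is at most $2(q'-q)$.

For (i), take $q'=p_c$ and split a self-avoiding path at its first edge that is not $q$-open. The BK inequality and \eqref{eq:conv} give
$$\tau(x)-\tau_q(x)\le2\e\sum_{z,z'\text{ neighbors}}\tau(z)\,\tau(x-z')\lesssim\e\,g_4(x)=\e(1+|x|)^2g_2(x).$$
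By Lemma~\ref{L:two} this implies (i), if $c_*$ is small and $\e_0$ is so small that $\ell\ge2$.

For (ii) and (iii), take $q'=p$ and keep only the extra edges with both ends in $B_{2\ell}$. Removing from a self-avoiding open path that starts at $0$ its edges that are not $q$-open, we obtain disjoint $q$-open pieces. We number them $j=0,1,\dots$ Let $E_j(t)$ be the event that for some such path, the piece $j$ exists and its endpoints are at distance at least $t$. We sum over the first $j$ removed edges and use the BK inequality:
\begin{equation}\label{eq:pieces}
\Prob[E_j(t)]\le\Big(8d\,\e\,\sup_x\sum_{z\in B_{2\ell}}\tau(x-z)\Big)^j\pi_q(t)\le8^{-j}\pi_q(t).
\end{equation}
The second inequality holds if $c_*$ is small, because the sum is $\lesssim\ell^2$.

The last piece of a path starts in $B_{2\ell}$. So if the path ends in $\{|x|\ge t\}$, then $E_j(t-2\ell)$ occurs for some $j$. Summing \eqref{eq:pieces} gives (iii).

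Now let $0<t\le2\ell$. The event defining $\pi_p(t)$ involves only edges in $B_{2\ell}$. If it occurs, then by the triangle inequality $E_j(2^{-j-1}t-1)$ occurs for some $j$. By Lemma~\ref{L:arm}, $\pi_q(s-1)\lesssim s^{-2}$ for all $s>0$. Hence $\pi_p(t)\lesssim\sum_j8^{-j}4^jt^{-2}\lesssim t^{-2}$, which is (ii).
\qed

\subsection{Proof of Lemma~\ref{L:bridge}}
Consider first the $r$ edges of a single segment, and write $\Prob_q$ for the product measure with parameter $q$ on them. Let $E$ be an increasing event that is neither empty nor sure. Some edge is pivotal for $E$ in some configuration. So Russo's formula gives $\frac{d}{dq}\Prob_q[E]\ge p_c^r$ for $q\in[p_c,\frac12]$. If the whole segment is opened in addition with probability $\sigma$, the probability of $E$ becomes at most
$$\Prob_q[E]+\sigma\le\Prob_{q'}[E],\qquad q':=q+p_c^{-r}\sigma,$$
provided that $p_c\le q$ and $q'\le\frac12$. Hence the resulting law is dominated by $\Prob_{q'}$.

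The segments $[y,y+r\ee_1]$ with $y_1$ in a fixed residue class modulo $r$ are edge-disjoint. By independence, adding the marked segments of one class to percolation with parameter $q$ gives a configuration dominated by percolation with parameter $q'$. We add the $r$ classes one after the other, starting from $q=p_c$.
\qed

\subsection{Proof of Lemma~\ref{L:one}}
Note that $x\notin S$, since $\delta<1$. Let $C(x)$ be the $p_c$-open cluster of $x$ in the whole lattice. Let $A=B_L-v\subset B_{3L/2}$ and $\mathcal N=\#(C(x)\cap A)$, so that $\#Z\le\mathcal N$. In this proof the constants in $\lesssim$ do not depend on $M,r,\delta,c_1$.

\step1{Moments of $\mathcal N$.}
All $y\in A$ satisfy $L/2\le|x-y|\le6L$. By Lemmas~\ref{L:two} and~\ref{L:arm} there is $c_2=c_2(d)>0$ such that
\begin{equation}\label{eq:N1}
\expec{\mathcal N}\ge5c_2L^2,\qquad\Prob[\mathcal N>0]\lesssim L^{-2}.
\end{equation}
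The sum $\sum_{y\in A}\tau(y-u)$ is $\lesssim L^2$ for all $u$, and $\lesssim L^d|u|^{2-d}$ for $|u|>8L$. Hence \eqref{eq:tree3} gives
\begin{equation}\label{eq:N2}
\expec{\mathcal N^2}\le\sum_u\tau(x-u)\Big(\sum_{y\in A}\tau(y-u)\Big)^2\lesssim L^6+L^{2d}\sum_{|u|>8L}|u|^{6-3d}\lesssim L^6.
\end{equation}

\step2{The mean of $\#Z$.}
A point $y\in C(x)\cap A$ can fail to lie in $Z$ for four reasons. For each of them we bound the expected number of such points.
\begin{enumerate}[(1)]
\item $C(x)\not\subset B_{ML}$. By \eqref{eq:N2} and Lemma~\ref{L:arm} this accounts for at most
$$\expec{\mathcal N^2}^{1/2}\pi_{p_c}\big((M-4)L\big)^{1/2}\lesssim\frac{L^2}{M-4}.$$
\item $C(x)\subset B_{ML}$, but $y\notin\Cl$. Then a self-avoiding open path from $x$ to $y$ visits $S$. By the BK inequality this accounts for at most
$$\sum_{z\in S}\tau(x-z)\sum_{y\in A}\tau(y-z)\lesssim\delta L^2.$$
\item $y+v\in H$. By \eqref{eq:conv} this accounts for $\lesssim(\#H)^{2/d}\le c_1^{2/d}L^2$.
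\item $y\in\Cl$ and $\sum_{z\in\Cl}g_2(y+v-z)>\delta/4$. By Markov's inequality, \eqref{eq:tree3} with $\Lambda=B_{ML}$, and \eqref{eq:conv}, this accounts for at most
$$\frac4\delta\sum_{u\in B_{ML}}\tau(x-u)\sum_{y,z}\tau(y-u)\,\tau(z-u)\,g_2(y+v-z)\lesssim\delta^{-1}M^2L^2(1+r)^{6-d}.$$
\end{enumerate}
We choose $M$ large, $\delta$ and $c_1$ small, and then $r$ large, so that each of the four bounds is at most $c_2L^2$. By \eqref{eq:N1}, $\expec{\#Z}\ge c_2L^2$.

\step3{Conclusion.}
By Step~2 and the Cauchy--Schwarz inequality,
$$c_2L^2\le\expec{\#Z}\le c_1L^4\,\Prob[\mathcal N>0]+\expec{\mathcal N^2}^{1/2}\,\Prob[\#Z\ge c_1L^4]^{1/2}.$$
Decreasing $c_1$ does not affect Step~2. For small $c_1$ the first term on the right is at most $\frac12c_2L^2$, by \eqref{eq:N1}. Then \eqref{eq:N2} gives $\Prob[\#Z\ge c_1L^4]\gtrsim L^{-2}$, with a constant independent of $c_1$. The lemma follows by decreasing $c_1$ once more.
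\qed

\end{document}
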